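# Sublinear One-Sided Testers for All Hereditary Properties with Small Separators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider one-sided error testing of hereditary properties of bounded-degree graphs. Sublinear testers are known for minor-closed properties. We show that small separators suffice: every hereditary hyperfinite property has a one-sided tester with $o(n)$ queries. Suppose that deleting a $\delta(k)$ fraction of the vertices breaks every member of the property into components of size at most $k$. Then our query complexity is $\tilde O(\sqrt n)$ if $\delta(k)=k^{-\Omega(1)}$, it is $n^{1/2+o(1)}$ if $\delta(k)=o(1/\log k)$, and it is $n^{1-\Omega(1)}$ if $\delta(k)=O(1/\log k)$. The first case includes all minor-closed properties, for which the previous bound was $n^{1/2+o(1)}$. It also includes $1$-planar graphs, string graphs, unit disk graphs and graphs excluding an induced minor. Lower bounds show that both thresholds at $1/\log k$ are sharp, and that polylogarithmic factors are necessary in the first case.

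## 1 Introduction

Planar graphs can be cut into small pieces by deleting few vertices. The same holds for graphs excluding a minor [2], and for many classes that exclude no minor, such as three-dimensional grids. In this paper we ask whether this fact alone lets us find, with few queries, a proof that a given graph lies outside such a class.

We work in the bounded-degree model of Goldreich and Ron [12]. A tester reads adjacency lists. It has to accept graphs that have the property and reject graphs that are far from having it. A tester with *one-sided error* may reject only after it has seen a witness against the property.

Benjamini, Schramm and Shapira [4] showed that minor-closed properties are testable with two-sided error and constantly many queries. They conjectured that $O(\sqrt n)$ queries suffice with one-sided error. Czumaj et al. [5] obtained $\tilde O(\sqrt n)$ for forbidden cycle minors, together with an $\Omega(\sqrt n)$ lower bound. Fichtenberger, Levi, Vasudev and Wötzel [10] obtained $\tilde O(n^{2/3})$ for outerplanarity and related properties. They asked whether partitioning can reach $\tilde O(\sqrt n)$, and whether it applies to more forbidden minors. Kumar, Seshadhri and Stolman [19] then obtained $n^{1/2+o(1)}$ for every forbidden minor.

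For two-sided error, minors turned out to be inessential: Newman and Sohler [24] proved that every hyperfinite property is testable with constantly many queries. We prove a one-sided counterpart for hereditary properties, and we determine how its complexity depends on the separators.

### 1.1 Our results

All graphs have maximum degree at most a constant $\Delta$. A property is *hereditary* if it is closed under induced subgraphs, *monotone* if it is closed under subgraphs, and *additive* if it is closed under disjoint unions.

Let $\mathrm{frag}_k(G)$ be the least number of vertices whose deletion leaves components of at most $k$ vertices. The *profile* of a property $\mathcal P$ is
$$\delta_{\mathcal P}(k)=\sup_{G\in\mathcal P}\frac{\mathrm{frag}_k(G)}{|V(G)|},$$
and $\mathcal P$ is *hyperfinite* if $\delta_{\mathcal P}(k)\to0$.

**Theorem 1.** *Let $\mathcal P$ be hereditary and hyperfinite, and let $\epsilon>0$. Then $\mathcal P$ has a one-sided $\epsilon$-tester with $o(n)$ queries. More precisely, for some $c=c(\mathcal P,\epsilon,\Delta)>0$, the query complexity is at most*

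- *(a) $\sqrt n\,(\log n)^{O(1/\beta)}$, if $\delta_{\mathcal P}(k)=O(k^{-\beta})$ with $0<\beta\le1$;*
- *(b) $n^{1/2+o(1)}$, if $\delta_{\mathcal P}(k)=o(1/\log k)$;*
- *(c) $O(n^{1-c})$, if $\delta_{\mathcal P}(k)=O(1/\log k)$;*
- *(d) $O\big(n\exp(-c\min\{\ln n,\,1/\delta_{\mathcal P}(\sqrt n)\})\big)$ in general.*

A *balanced separator* of an $N$-vertex graph is a set whose deletion leaves components of at most $2N/3$ vertices. For additive properties, the existence of sublinear separators is enough.

**Theorem 2.** *Let $\mathcal P$ be hereditary and additive. If its $N$-vertex members have balanced separators of size $o(N)$, then for every $\epsilon>0$ it has a one-sided $\epsilon$-tester with $o(n)$ queries.*

Separators of size $O(N^{1-\beta})$ give the profile in Theorem 1(a). We obtain the following consequence.

**Corollary 3.** *Each of the following properties of bounded-degree graphs, and every hereditary subproperty of it, is testable with one-sided error and $\tilde O(\sqrt n)$ queries:*

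- *excluding a fixed minor [2] or a fixed induced minor [18];*
- *being $k$-planar, for fixed $k$ [7];*
- *being a string graph [20];*
- *being an intersection graph of balls in a fixed dimension [23];*
- *belonging to a fixed hereditary class of polynomial expansion [8].*

The citations are to the respective separator theorems. The next theorem shows that none of our hypotheses can be relaxed.

**Theorem 4.** *Let $\Delta=3$. There is an absolute constant $\epsilon_0>0$ such that, in each case below, some monotone additive property $\mathcal P$ as described forces every one-sided $\epsilon_0$-tester to make the stated number of queries.*

- *(a) For $0<\beta<1$: profile $O(k^{-\beta})$, and $\Omega(\sqrt n\,(\log n)^{(1/\beta-1)/2})$ queries.*
- *(b) For $B>0$: profile at most $B/\ln k$ for large $k$, and $n^{a}$ queries, where $a=a(B)>1/2$ and $a(B)\to1$ as $B\to\infty$.*
- *(c) For any nonincreasing $\delta(k)\to0$ such that $\delta(k)\ln k\to\infty$ and $k\delta(k)\ge4$ is nondecreasing: profile at most $\delta$, and $n\exp(-O(1/\delta(n)))$ queries.*
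- *(d) For $\gamma>0$: balanced separators of size at most $\gamma N$ for large $N$, and $\Omega(n)$ queries.*

For example, the worst-case complexity is $\sqrt n(\log n)^{\Theta(1/\beta)}$ for profile $k^{-\beta}$ with $\beta\le 1/2$. It is $n/(\log n)^{\Theta(1)}$ for profile $1/\log\log k$.

Our bounds concern queries. We make no claim about running time, since an arbitrary hereditary property need not be decidable.

### 1.2 Related Work

Two earlier results are closest to ours. Czumaj, Shapira and Sohler [6] test hereditary properties with one-sided error and constantly many queries, under the promise that the *input* comes from a non-expanding family. Our inputs are arbitrary graphs, and the difficulty lies in the inputs that violate this promise. Kumar et al. [19] handle arbitrary inputs, but the witness they find in an expanding graph is a fixed minor. Such a witness says nothing against a class like the $1$-planar graphs, which contains every graph as a minor once the degree bound permits it.

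Ito, Khoury and Newman [15] characterize the monotone and hereditary properties that have one-sided testers with constantly many queries. Partition oracles [13] give two-sided testers for hyperfinite properties. For constraint satisfaction, Fei [9] and Yoshida [26] recently showed that sublinear testability is equivalent to bounded width. That classification concerns homomorphism properties and does not cover the properties studied here.

### 1.3 Challenges and Techniques

If the input splits into pieces that we can explore, we examine a few random pieces. Otherwise we have to exhibit a subgraph without small separators. Any subgraph of sublinear size in a random cubic graph is very sparse. The best we can hope to find is therefore an expander whose edges have been replaced by paths, and the lengths of these paths decide which properties it refutes.

Our first algorithm finds a dense minor whose branch sets have radius $O(\log n)$. It can be viewed as a sublinear version of the alternative between separators and shallow minors due to Plotkin, Rao and Smith [25]. Its outline comes from [19]: walk from a seed to several terminals, then join the terminals by colliding random walks. The walks in [19] have length $n^{\Omega(1)}$. We obtain length $O(\log n)$, and minors of growing size, from the fact that the entropy of a walk can increase by at most $\ln n$. Such entropy arguments are classical for random walks; see [3].

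For profiles of order $1/\log k$ or larger, paths of logarithmic length are too long. Our second algorithm builds a network that spans the whole graph, has paths of length $O(\log M)$, and costs about $n/M$ queries. Like [10, 21], it groups cells around random centers into super clusters. Here, however, the super clusters are obtained from a separator of the explored network. If the network has no small separator, it is a witness. If it has one, a sample compression argument in the spirit of [16, 22] shows that the separator extends to the unexplored graph.

We leave open the optimal exponent for profiles of order exactly $1/\log k$.

## 2 Preliminaries

The input is a simple graph $G=(V,E)$ with $n$ vertices and maximum degree at most $\Delta$. It is *$\epsilon$-far* from $\mathcal P$ if more than $\epsilon\Delta n$ edges must be modified to obtain a member of $\mathcal P$. A *one-sided $\epsilon$-tester* always accepts members of $\mathcal P$, and rejects $\epsilon$-far graphs with probability at least $2/3$.

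To *query a vertex* means to read its adjacency list. We write $\Gamma_r(v)$ for the ball of radius $r$ around $v$. We may assume that $\mathcal P$ is infinite, that $\epsilon<1$, and that $n$ is large. Constants may depend on $\mathcal P$, $\epsilon$ and $\Delta$. Throughout, $\alpha=\epsilon/1000$.

A *slot* is a pair $(v,i)\in V\times[\Delta]$. Let $v_i$ be the $i$-th neighbor of $v$, or $v$ itself if there is none. A *walk* at $v$ stays put with probability $1/2$, and otherwise moves to $v_i$ for a uniform $i$. Its $t$-step transition probabilities $p_t(u,v)$ form a symmetric, doubly stochastic matrix.

If we run a Poisson number of walks, the numbers of walks with different outcomes are independent Poisson variables. Since $1-e^{-x}\ge\min(x,1)/2$, this gives the following fact.

**Fact 5.** *Suppose two independent Poisson collections of walks end at each vertex $z$ with intensities $a(z)$ and $b(z)$. The probability that no vertex is an endpoint in both collections is at most $\exp\big(-\frac14\sum_z\min(a(z),1)\min(b(z),1)\big)$.*

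Suppose the $N$-vertex members of a hereditary class have balanced separators of size at most $\phi(N)N$, where $\phi$ is nonincreasing. Separate recursively, and charge each separator evenly to the component that it splits. This shows that every member $F$ satisfies
$$\mathrm{frag}_k(F)\le |V(F)|\sum_{j\ge0:\ (3/2)^jk\le|V(F)|}\phi\big((3/2)^jk\big).\tag{1}$$
In particular, $\phi(N)=O(N^{-\beta})$ implies $\delta_{\mathcal P}(k)=O(k^{-\beta})$.

We use three known results.

- **Correlated sampling** [17]. Finitely many distributions on a finite set can be coupled so that any two of them disagree with probability at most twice their total variation distance.
- **Subdivided cliques** [1, 11]. A graph with $y$ vertices and at least $\theta y^2$ edges contains the $1$-subdivision of a clique on $\lfloor\theta^{3/2}y^{1/2}\rfloor$ vertices.
- **Cubic expanders** [14]. There is an absolute constant $c_0>0$ such that, for every large even $N$, some cubic $N$-vertex graph keeps a component of more than $N/2$ vertices after any deletion of fewer than $c_0N$ vertices.

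## 3 Separability and Evidence Against the Property

In this section we describe the two kinds of witnesses that our testers find. The first is a dense shallow minor.

**Lemma 6.** *Let $h$ be a large integer and $y=h^6$. Suppose that $G$ contains at most $y$ disjoint vertex sets, each inducing a connected graph of radius at most $L$, and that at least $y^2/(30h)$ pairs of these sets are adjacent. Then their union contains a nonempty set $S$ with*
$$\mathrm{frag}_h(G[S])\ge\frac{c_0|S|}{8(L+1)}.$$

**Proof.** Consider the graph whose vertices are the sets and whose edges are the adjacent pairs. It contains a $1$-subdivided clique of order $\lfloor(30h)^{-3/2}h^3\rfloor\ge2h+2$. Hence it contains the $1$-subdivision of a cubic expander $Y$ on $N=2h+2$ vertices.

This subdivision uses $5N/2$ of the sets. In each of them, keep only the at most three paths of length at most $L$ that lead from its center to the required edges. Let $S$ be the set of vertices kept. Then $|S|\le8N(L+1)$.

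Suppose we delete fewer than $c_0N$ vertices of $S$. Charge each to the vertex of $Y$ represented by its set, or to an endpoint of the edge of $Y$ represented by its set. The uncharged vertices of $Y$ contain a connected set of more than $h$ vertices. This set lifts to a connected subgraph of what remains of $G[S]$. ∎

The second kind of witness comes from a partition. Call a partition of $V$ *fine* if at most $\epsilon\Delta n/4$ edges join different parts. The hyperfinite case of the next lemma follows the argument of [6].

**Lemma 7.** *Let $\mathcal P$ be hereditary, and either additive or hyperfinite. There are constants $K$ and $R$ with the following property. Suppose that $G$ is $\epsilon$-far from $\mathcal P$, fix a fine partition, and choose $R$ vertices independently and uniformly. With probability at least $0.99$, every set that contains their parts and their balls of radius $K$ induces a graph outside $\mathcal P$.*

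**Proof.** Call a part *bad* if it induces a graph outside $\mathcal P$. If bad parts cover at least $\epsilon n/4$ vertices, the sample hits one with the required probability.

Otherwise, split the bad parts into singletons. Now every part induces a member of $\mathcal P$, and at most $\epsilon\Delta n/2$ edges are cut. If $\mathcal P$ is additive, this contradicts the assumption that $G$ is $\epsilon$-far.

So let $\mathcal P$ be hyperfinite, and choose $K$ with $\delta_{\mathcal P}(K)\le\epsilon/8$. Refine the partition into connected parts of at most $K$ vertices, cutting at most $\epsilon\Delta n/8$ further edges. Let $\tau$ be the number of isomorphism types of connected graphs on at most $K$ vertices. Call a type *frequent* if parts of that type cover at least $\epsilon n/(8\tau)$ vertices.

Delete all cut edges and all edges in parts of infrequent type. This removes at most $3\epsilon\Delta n/4$ edges, so the resulting graph is not in $\mathcal P$. It is an induced subgraph of a disjoint union of frequent types, because each leftover isolated vertex can be taken from an additional copy. Hence, for some $j$, the union of $j$ copies of each frequent type is not in $\mathcal P$. There are only finitely many possible sets of frequent types, so $j$ can be bounded by a constant.

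For a large constant $R$, the sample hits each frequent type at least $j$ times with probability $0.995$. With probability $1-o(1)$, the sampled vertices have pairwise distance more than $2K+1$. Their refined parts are then distinct and nonadjacent, and they lie in the balls of radius $K$. These parts contain the forbidden induced subgraph. ∎

## 4 Underlying Partitions

We use two partitions. *Local clusters* cover the vertices from which walks spread slowly, and appear only in the analysis. *Super clusters* cover the remaining vertices, and are computed by the second algorithm.

### 4.1 Local Clusters

For a parameter $k\ge2$, define
$$T=\left\lceil\frac{32\ln(2k)}{\alpha^2}\right\rceil,\qquad W(v,w)=\min\{p_T(v,w),1/k\},\qquad\lambda(v)=\sum_wW(v,w).$$
The matrix $W$ is symmetric. The quantity $\lambda(v)\in[0,1]$ measures how much of the walk from $v$ has spread out.

**Lemma 8.** *There is a random labeling $\ell:V\to V\cup\{\bot\}$ such that:*

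1. *if $\ell(v)\ne\bot$, then $\ell(v)\in\Gamma_T(v)$;*
2. *$\Pr[\ell(v)=\bot]\le\lambda(v)$;*
3. *in expectation, at most $\alpha\Delta n$ edges have endpoints with different labels.*

**Proof.** Put $\eta=1/k$ and $\psi(x)=-x\ln(x+\eta)$. Since $\psi''(x)\le-1/(x+\eta)$, we have
$$\psi\Big(\frac{a+b}2\Big)\ge\frac{\psi(a)+\psi(b)}2+\frac{(a-b)^2}{8(\max(a,b)+\eta)}.\tag{2}$$

Let $\Phi_t=\sum_{v,w}\psi(p_t(v,w))$. Then $-n\ln2\le\Phi_t\le n\ln k$. For an edge $uv$, let $d_t(u,v)$ be the sum of $|p_t(u,w)-p_t(v,w)|$ over those $w$ for which at least one of the two probabilities exceeds $\eta$. Over these $w$, the terms $\max(p_t(u,w),p_t(v,w))+\eta$ sum to at most $4$.

The number $p_{t+1}(v,w)$ is the average over $i$ of $\frac12(p_t(v,w)+p_t(v_i,w))$. Concavity, (2) and the Cauchy–Schwarz inequality therefore give
$$\Phi_{t+1}-\Phi_t\ge\frac1{16\Delta}\sum_{uv\in E}d_t(u,v)^2.$$
For some $t<T$, the left side is at most $n\ln(2k)/T$. For this $t$, Cauchy–Schwarz yields
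$$\sum_{uv\in E}d_t(u,v)\le\Delta n\sqrt{8\ln(2k)/T}\le\alpha\Delta n/2.$$

Associate with $v$ the distribution that gives mass $\max\{p_t(v,w)-\eta,0\}$ to each vertex $w$ and the remaining mass to $\bot$. For an edge $uv$, these distributions have total variation distance at most $d_t(u,v)$. Correlated sampling now gives a labeling that satisfies items 1 and 3.

Finally, $\Pr[\ell(v)=\bot]=\sum_w\min\{p_t(v,w),\eta\}$. This sum is nondecreasing in $t$, because $x\mapsto\min\{x,\eta\}$ is concave and the walk is doubly stochastic. Item 2 follows. ∎

A *local cluster* is a class of vertices with the same label other than $\bot$. It is contained in $\Gamma_{2T}(v)$ for each of its vertices $v$.

### 4.2 Cells and Super Clusters

**Parameters.** Let $M$ be at least a sufficiently large constant. Put $k=M^7$, so that $T=O(\log M)$. Fix constants $D\ge10$ and $C\ge7$ such that
$$(5/D)\ln(4D)\le\alpha/8\qquad\text{and}\qquad(\Delta+1)^{2T+1}\le M^{C-1}.$$
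Assume $n\ge M^{2C}$, and set $m=\lceil2Dn/M^6\rceil$ and $\kappa=n/M^C$.

**Centers.** Each vertex becomes a *center* independently with probability $M^{-6}$. From each center, run a Poisson number of walks of length $T$, with mean $M^5$. Let $\Lambda$ be the subgraph formed by the centers and these walks. Fix a breadth-first forest of $\Lambda$ rooted at the centers. Its depth is at most $T$. Order its vertices tree by tree, each tree in preorder.

**Anchors.** Each vertex $v$ has its own Poisson collection of *private walks* of length $T$, with mean $M^2$. They are generated only when needed. If one of them ends in $\Lambda$, then $v$ is *attached*. The first such walk is the *link* of $v$, and its endpoint is the *anchor* of $v$.

**Samples.** A slot is *active* if it represents an edge whose two endpoints are attached. Sample $m$ slots independently and uniformly. The *trace* of a sampled edge consists of its endpoints and all vertices of their private walks. A sample is *good* if it is active and its trace is disjoint from the traces of all other samples.

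**Cells.** List the anchors of the endpoints of the good samples in the order of the forest. Each vertex occurs at most twice in this list. Divide the ordered forest into intervals, called *cells*, by starting a new interval at every root and at the vertex holding every $D$-th entry of the list. Each cell lies in one tree and holds at most $D+1$ entries.

The *skeleton* of a cell is the smallest subtree containing the listed anchors in that cell. Let $S$ be the set of vertices in the skeletons and in the links of the good samples. Every skeleton is covered by the paths from its anchors to their root, so $|S|\le4m(T+1)$.

**Super clusters.** Choose a smallest set $X\subseteq S$ such that the components of $G[S]-X$ have at most $\kappa$ vertices. A good sample is *kept* if $X$ avoids its two links and the skeletons of the cells containing its two anchors. For every kept sample, merge these two cells. The resulting unions of cells are the *super clusters*. An active slot is *split* if its two anchors lie in different super clusters.

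If a super cluster has more than one cell, each of its cells has an anchor in the same component of $G[S]-X$. Hence every super cluster has at most $\kappa$ cells.

We first show that vertices from which walks spread are usually attached.

**Lemma 9.** *The expected sum of $\lambda(v)$ over the unattached vertices $v$ is at most $4\alpha n$.*

**Proof.** Let $Y_w$ be the sum of $W(c,w)$ over all centers $c$. Its mean is $M^{-6}\lambda(w)$, and its variance is at most $M^{-13}\lambda(w)$. Call $w$ *covered* if $Y_w\ge M^{-6}\alpha^2/2$. By Chebyshev's inequality, a vertex with $\lambda(w)\ge\alpha^2$ is uncovered with probability at most $4/(\alpha^2M)$.

Thus the expected sum of $\lambda(w)$ over uncovered $w$ is at most $1.25\alpha^2n$. By the symmetry of $W$, in expectation at most $2.5\alpha n$ vertices $v$ place $W$-mass more than $\alpha/2$ on uncovered vertices.

Fix the centers, and consider any other vertex $v$ with $\lambda(v)\ge\alpha$. It places $W$-mass at least $\alpha/2$ on covered vertices. At a covered vertex $w$, the walks of the centers end with intensity at least $\alpha^2/(2M)$. The private walks of $v$ end there with intensity at least $M^2W(v,w)$. Both lower bounds are at most $1$. By Fact 5, $v$ is unattached with probability at most $\exp(-\alpha^3M/16)\le\alpha/2$.

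The vertices with $\lambda(v)<\alpha$ contribute at most $\alpha n$ more. ∎

Next we show that the separator $X$ extends to the whole graph. For a sufficiently small constant $\gamma>0$, consider the condition
$$\mathrm{frag}_\kappa(F)\le\frac{\gamma\,|V(F)|}{\ln M}\quad\text{for all }F\in\mathcal P\text{ with at most }n\text{ vertices}.\tag{3}$$

**Lemma 10.** *Assume (3). With probability at least $0.99$, either $G[S]\notin\mathcal P$ or at most $4\alpha\Delta n$ slots are split.*

**Proof.** We first bound the number of split samples, and then pass from the sample to all slots.

*Samples whose traces meet.* Summed over all starting vertices, the expected number of visits of private walks to any fixed vertex is $M^2(T+1)$. A given vertex is an endpoint of a random slot with probability at most $2/n$, and the private walks of distinct vertices are independent. Hence two samples have intersecting traces with probability $O(M^4T^2/n)$. The expected number of active samples that are not good is therefore $O(mT^2/M^2)$. With probability $0.995$, this number is at most $\alpha m/2$.

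*Samples that meet $X$.* The vertices below a forest edge form an interval in preorder. A skeleton that uses this edge has anchors both inside and outside the interval, so its cell straddles one of the interval's two ends. Thus each edge lies in at most two skeletons, and each vertex lies in at most $2\Delta+1$.

A vertex also lies in the trace of at most one good sample. So at most $|X|\big(1+(2\Delta+1)(D+1)\big)$ good samples are not kept. If $G[S]\in\mathcal P$, then (3) gives
$$|X|\le\frac{4\gamma m(T+1)}{\ln M}=O(\gamma m).$$
For small $\gamma$, at most $\alpha m/2$ good samples are not kept. Kept samples are not split, so at most $\alpha m$ samples are split in total.

*Compression.* By Chernoff's bound, we may assume that there are at most $m/D$ centers. Condition on the centers and on all walks. The samples are still independent and uniform.

There are at most $3m/D$ cells. The super clusters are determined by the at most $2m/D$ anchors that start cells, together with a spanning forest of the merges. Give each sample three bits, which record whether its first anchor starts a cell, whether its second anchor does, and whether it belongs to this spanning forest. At most $5m/D$ samples have a nonzero bit. The number of possible bit patterns is therefore at most
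$$(7eD/5)^{5m/D}\le(4D)^{5m/D}\le e^{\alpha m/8}.$$

Fix a pattern, and reveal the samples with a nonzero bit. They determine a candidate system of super clusters, where inactive samples are ignored. The other samples, at least $m/2$ in number, are independent of it. Suppose this system splits more than a $4\alpha$ fraction of all slots. By Chernoff's bound, it splits at most $\alpha m$ of the other samples with probability at most $e^{-\alpha m/4}$. A union bound over the patterns completes the proof. ∎

For an attached vertex $v$, let $N(v)$ be the union of $\Gamma_{2T}(v)$ and the balls $\Gamma_{2T}(c)$, where $c$ ranges over the roots of the trees that meet the super cluster of $v$'s anchor. For an unattached vertex, let $N(v)=\Gamma_{2T}(v)$.

**Lemma 11.** *Assume (3). With probability at least $0.95$, either $G[S]\notin\mathcal P$, or there is a fine partition in which the part of every vertex $v$ is contained in $N(v)$.*

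**Proof.** By Lemma 9 and Markov's inequality, with probability $0.98$ the sum of $\lambda(v)$ over unattached vertices is at most $200\alpha n$. Suppose that this holds, and that at most $4\alpha\Delta n$ slots are split.

Draw $\ell$ from Lemma 8, and use the local clusters as parts. Group the attached vertices labeled $\bot$ according to the super cluster of their anchor. Make the remaining vertices singletons. The expected number of cut edges, over $\ell$, is at most
$$\alpha\Delta n+4\alpha\Delta n+200\alpha\Delta n<\epsilon\Delta n/4.$$
So some choice of $\ell$ gives a fine partition. Every attached vertex is within distance $2T$ of the root of its anchor, which proves the containment. ∎

## 5 The Algorithms

We prove two more general statements, from which Theorems 1 and 2 follow.

**Theorem 12.** *Let $\mathcal P$ be hereditary and hyperfinite. There is a constant $c>0$ such that, for every integer $h$ with $\ln^2n\le h\le n^c$ and $\delta_{\mathcal P}(h)\le c/\ln n$, Algorithm 1 is a one-sided $\epsilon$-tester with $O(\sqrt n\,h^{15})$ queries.*

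**Theorem 13.** *Let $\mathcal P$ be hereditary, and either additive or hyperfinite. If $M$ is at least a sufficiently large constant, $n\ge M^{2C}$, and (3) holds, then Algorithm 2 is a one-sided $\epsilon$-tester with $O(n\log M/M)$ queries.*

**Proof of Theorems 1 and 2.** For Theorem 1(a), apply Theorem 12 with $h=\Theta\big((\ln n)^{\max\{2,1/\beta\}}\big)$. For (b), the choice $h=\lceil n^a\rceil$ is admissible for every small fixed $a>0$ and all large $n$. Let $a$ tend to zero sufficiently slowly.

For (d), apply Theorem 13 with
$$\ln M=\min\{(\ln n)/(2C),\ \gamma/\delta_{\mathcal P}(\sqrt n)\}.$$
Then $\kappa\ge\sqrt n$, so (3) holds, and $M\to\infty$. Part (c) is a special case of (d).

For Theorem 2, fix $M$. The sum in (1), taken with $k=\kappa$, has $O(\log M)$ terms, and each tends to zero as $n\to\infty$. So (3) holds for all large $n$. Since $M$ is arbitrary, the query complexity is $o(n)$. ∎

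Both algorithms query every vertex visited by their walks. The constant $R$ is taken from Lemma 7.

> **Algorithm 1.** Set $k=h^{32}$, $y=h^6$ and $J=\lceil8\ln n/(\alpha\ln h)\rceil$. Define $T$ as in Section 4.1.
> 1. Repeat $10h$ times:
>    - Choose a uniform vertex $w$. Run $y$ walks of length $T$ from $w$, and call their endpoints $a_1,\dots,a_y$.
>    - For each ordered pair $i\ne j$, run a Poisson number of walks of length $JT$ from $a_i$, with mean $2h\sqrt n$.
> 2. For each of $R$ uniform vertices $v$, query all of $\Gamma_{2T}(v)$.
> 3. Reject if and only if the queried vertices induce a graph outside $\mathcal P$.

> **Algorithm 2.**
> 1. Construct the centers, samples, cells and super clusters of Section 4.2.
> 2. For each of $R$ uniform vertices $v$, query all of $N(v)$.
> 3. Reject if and only if the queried vertices induce a graph outside $\mathcal P$.

### 5.1 Efficient Implementation

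In Algorithm 1 we have $T=O(\log h)$, and hence $JT=O(\log n)$. In particular, $JT+1\le h$. Step 1 makes $O(h\cdot y^2\cdot h\sqrt n\cdot JT)=O(\sqrt n\,h^{15})$ queries in expectation. Step 2 makes $h^{O(1)}$ queries, which is at most $\sqrt n$ when $c$ is small.

In Algorithm 2, the walks of the centers cost $O(nT/M)$ queries in expectation. Private walks are needed only for the endpoints of the samples and for the $R$ final vertices, and they cost $O(nT/M^4)$. Every vertex of $S$ lies on one of these walks, so $G[S]$, $X$ and the super clusters can be computed without further queries. Finally,
$$|N(v)|\le(\kappa+1)(\Delta+1)^{2T+1}=O(n/M).$$

To obtain worst-case bounds, stop and accept after $100$ times the bound on the expected number of queries. This loses at most $0.01$ in the rejection probability.

### 5.2 Correctness

Since $\mathcal P$ is hereditary, neither algorithm rejects a member of $\mathcal P$. It remains to show that they reject $\epsilon$-far graphs. We may assume that $2T\ge K$.

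**Proof of Theorem 13.** Apply Lemma 11. If $G[S]\notin\mathcal P$, the algorithm rejects. Otherwise, Lemma 7 applies to the resulting fine partition, which is independent of the $R$ final vertices. The rejection probability exceeds $0.9$. ∎

The analysis of Algorithm 1 rests on the following lemma.

**Lemma 14.** *Suppose that $\sum_v\lambda(v)\ge\alpha n$. With probability at least $1/(2h)$, one iteration of Step 1 visits sets that satisfy the hypothesis of Lemma 6 with some $L\le JT$.*

**Proof.** For the analysis, *mark* each $a_i$ independently with probability $W(w,a_i)/p_T(w,a_i)$. Given $w$, the probability that $a_i$ equals $a$ and is marked is then $W(w,a)$.

*Many pairs of walks overlap.* Let $H_t$ be the Shannon entropy of $p_t(v,\cdot)$, averaged over $v$. Since $0\le H_t\le\ln n$, some $L\in\{0,T,\dots,(J-1)T\}$ satisfies
$$H_{L+T}-H_L\le(\alpha/8)\ln h.$$
From now on we consider only the first $L$ steps of the walks from the $a_i$.

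Put $\nu_w=p_{L+T}(w,\cdot)$. If $w$ is uniform and $a$ is drawn from $p_T(w,\cdot)$, then $a$ is uniform, and
$$\mathbb E\,\mathrm{KL}\big(p_L(a,\cdot)\,\|\,\nu_w\big)=H_{L+T}-H_L.$$
Call $a$ *close* to $w$ if this divergence is at most $(\ln h)/4$. By Markov's inequality, $a$ fails to be close with probability at most $\alpha/2$. Hence $a_i$ is marked and close with probability at least $\alpha/2$.

For distributions $p$ and $\nu$, we have $\mathbb E_p[\max\{\ln(p/\nu),0\}]\le\mathrm{KL}(p\|\nu)+1$. Put $B=e^2\sqrt h$. For close $a$, let $f_a$ be the restriction of $p_L(a,\cdot)$ to the vertices where it is at most $B\nu_w$. By Markov's inequality, $f_a$ has mass at least $1/2$.

Define the *overlap* $O(a,a')=\sum_z\min\{p_L(a,z),p_L(a',z)\}$. For close $a$ and $a'$,
$$O(a,a')\ge\sum_z\frac{f_a(z)f_{a'}(z)}{B\nu_w(z)}.$$
Let $g_w=\sum_{a\text{ close}}W(w,a)f_a$. Its expected total mass is at least $\alpha/4$. By the Cauchy–Schwarz and Jensen inequalities, for $i\ne j$,
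$$\mathbb E\big[\mathbf 1_{a_i,a_j\text{ marked}}\,O(a_i,a_j)\big]\ge\frac1B\,\mathbb E\sum_z\frac{g_w(z)^2}{\nu_w(z)}\ge\frac{\alpha^2}{16B}\ge\frac4h.$$

Call $\{i,j\}$ *promising* if both $a_i$ and $a_j$ are marked and their overlap is at least $1/h$. Each pair is promising with probability at least $3/h$. Consequently, with probability at least $2/h$, at least a $1/h$ fraction of the pairs are promising.

*The walks rarely interfere.* Put $\xi=1/(8h^2y^2)$. Let $Z_j$ be the set of vertices that an $L$-step walk from $a_j$ visits with probability at least $\xi$. Then $a_j\in Z_j$ and $|Z_j|\le(L+1)/\xi\le8h^{15}$.

For every $t$ and $z$, double stochasticity gives $\sum_aW(w,a)p_t(a,z)\le1/k$. Let $\sigma$ be the sum, over marked $a_i$ and all $j\ne i$, of the probability that a walk from $a_i$ meets $Z_j$. Since $a_i$ and $a_j$ are independent given $w$,
$$\mathbb E\,\sigma\le y^2\cdot8h^{15}\cdot(L+1)/k\le8h^{-4}.$$
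So $\sigma\le1/(8h)$ except with probability at most $1/h$. With probability at least $1/h$, this bound holds and there are at least $\binom y2/h$ promising pairs. Condition on such an outcome.

*Joining the pairs.* For each marked $a_i$, start with $B_i=\{a_i\}$. We enlarge these sets while keeping them disjoint, of radius at most $L$ around $a_i$, and disjoint from $Z_j$ for every $j\ne i$. These conditions hold initially because $\sigma<1$.

Process the promising pairs one at a time. Call a walk from $a_i$ *clean* if it avoids $Z_j$ and the current set $B_j$ for every $j\ne i$. The sets $B_j$ with $j\neq i$ contain at most $y^2h$ vertices in total, none of them in $Z_i$. A walk from $a_i$ therefore fails to be clean with probability at most
$$\sigma+y^2h\xi\le1/(4h).$$

For the current pair $\{i,j\}$, the endpoint measures of the clean walks from $a_i$ and $a_j$ thus have a pointwise minimum $\mu$ of mass at least $1/(2h)$. The two collections of walks assigned to this pair are independent of the earlier choices. With $s=2h\sqrt n$, we have
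$$\sum_z\min\{s\mu(z),1\}^2\ge\min\Big\{1,\ \frac{s^2}n\Big(\sum_z\mu(z)\Big)^2\Big\}=1.$$
By Fact 5, two clean walks have a common endpoint with probability at least $1/5$.

If this happens, let $z$ be the first vertex of the walk from $a_i$ that lies on the walk from $a_j$. Cleanliness implies $z\ne a_i$. Add to $B_i$ the part of the first walk strictly before $z$, and add to $B_j$ the part of the second walk up to $z$. The conditions are preserved, and $B_i$ and $B_j$ are now adjacent.

By Chernoff's bound, with probability $1-o(1)$ at least a tenth of the promising pairs succeed. This gives at least $y^2/(30h)$ adjacent pairs. ∎

**Proof of Theorem 12.** Suppose first that $\sum_v\lambda(v)<\alpha n$. Take the local clusters of Lemma 8 as parts, and make the vertices labeled $\bot$ singletons. The expected number of cut edges is at most $2\alpha\Delta n$, so some such partition is fine. The part of $v$ lies in $\Gamma_{2T}(v)$. By Lemma 7, Step 2 finds a witness with probability at least $0.99$.

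Otherwise, by Lemma 14, some iteration succeeds with probability at least $1-e^{-5}$. Lemma 6 then gives a set $S$ of queried vertices with
$$\frac{\mathrm{frag}_h(G[S])}{|S|}\ge\frac{c_0}{8(JT+1)}>\frac c{\ln n}\ge\delta_{\mathcal P}(h),$$
provided that $c$ is small. Hence $G[S]\notin\mathcal P$, and the algorithm rejects. ∎

## 6 Lower Bounds

Let $\delta:\mathbb N\to(0,\infty)$ be nonincreasing, and suppose that $k\delta(k)$ is nondecreasing and at least $4$. Let $\mathcal P_\delta$ consist of the graphs of maximum degree at most $3$ in which every subgraph $F$ satisfies $\mathrm{frag}_k(F)\le\delta(k)|V(F)|$ for all $k$. This property is monotone and additive, and its profile is at most $\delta$. We take $n$ even; for odd $n$, add an isolated vertex.

**Theorem 15.** *There are absolute constants $A,\delta_0,\epsilon_0>0$ such that the following holds when $\lim\delta(k)<\delta_0$ and $n$ is large. Let $\sqrt n\le q\le n/A$, and put $\rho=\ln(n/q)$ and $k^*=\lceil\rho q^2/n\rceil$. If $\delta(k^*)\ge A/\rho$, then $\mathcal P_\delta$ has no one-sided $\epsilon_0$-tester with $q$ queries.*

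**Proof.** Take $A=2500$. Let $G$ be the union of three independent uniform perfect matchings, with parallel edges merged. By the standard expansion bound for this model, with probability $1-o(1)$ every set of between $n/3$ and $2n/3$ vertices has $\Omega(n)$ outgoing edges. Every large member of $\mathcal P_\delta$ has such a set with at most $3\delta_0n$ outgoing edges. So $G$ is $\epsilon_0$-far from $\mathcal P_\delta$, for suitable absolute constants $\delta_0$ and $\epsilon_0$.

Answer each query by revealing all three partners of the queried vertex. The revealed graph $G'$ has at most $4q$ vertices. A newly revealed partner has been seen before with probability at most $8q/n$. By Markov's inequality, with probability $0.99$ the graph $G'$ has cycle rank at most $2400q^2/n$.

We also need a local bound. Consider connected subgraphs of $G$ with $N\le4q$ vertices and $N+r$ edges, where $r\ge1$. Such a subgraph is described by:

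- a root, chosen in $n$ ways;
- a spanning tree with edges colored by their matchings, chosen in at most $8^N$ ways;
- $r+1$ further edges, chosen in at most $8^NN^{r+1}$ ways.

Each further edge is present with conditional probability at most $2/n$. The expected number of these subgraphs is thus at most $2N\,64^N(2N/n)^r$. Since $2N/n\le e^{-\rho/2}$, for $r\ge20N/\rho$ this is at most
$$2N\,64^N(2N/n)^{1/2}e^{-5N}.$$
Summing over $N$ and $r\le N$ gives $o(1)$. So, with probability $1-o(1)$, every connected subgraph on $N\le4q$ vertices has cycle rank at most $1+20N/\rho$.

We claim that these two bounds imply $G'\in\mathcal P_\delta$. It suffices to consider a connected subgraph $F$ of $G'$ with $N>k$ vertices. Delete one endpoint of each edge outside a spanning tree. The remaining forest can be broken into components of at most $k$ vertices by at most $N/k$ further deletions. Hence
$$\frac{\mathrm{frag}_k(F)}N\le\min\Big\{\frac2k+\frac{20}\rho,\ \ \frac{1+2400q^2/n}k\Big\}.$$
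If $k\le k^*$, the first expression is at most $\delta(k)$, because $\delta(k)\ge\max\{4/k,A/\rho\}$. If $k>k^*$, the second is at most $\delta(k)$, because $k\delta(k)\ge k^*\delta(k^*)\ge Aq^2/n$. This proves the claim.

The graph $G'$, padded with isolated vertices, belongs to $\mathcal P_\delta$ and gives the same answers to all queries that were made. A one-sided tester must therefore accept. It rejects $G$ with probability at most $0.01+o(1)$, although $G$ is $\epsilon_0$-far with probability $1-o(1)$. ∎

**Proof of Theorem 4.** Apply Theorem 15 with the following choices.

- (a) Take $\delta(k)=4k^{-\beta}$ and $q=c\sqrt n\,(\ln n)^{(1/\beta-1)/2}$, for a small constant $c$.
- (b) Take $\delta(k)=\max\{4/k,\,B/\ln(ek)\}$ and $q=n^a$, for any $a$ with $1/2<a<(A+B)/(2A+B)$.
- (c) Take $q=n\exp(-A/\delta(n))$, and use $k^*\le n$.
- (d) Assume $\gamma<\min\{\delta_0,1\}$. Take $\delta(k)=\max\{4/k,\gamma\}$ and $q=ne^{-A/\gamma}$. ∎
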